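# The Lifshitz–Slyozov–Wagner coarsening law for the Becker–Döring equations with any number of components

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that supercritical solutions of the Becker–Döring equations coarsen with the exponent predicted by Lifshitz, Slyozov and Wagner. We bound the free energy and the size of the large clusters from above and below at every large time, and the bounds match up to logarithms. For the classical one-component equations the result holds for all initial data of finite supercritical mass, and the power of the logarithm in the decay estimate is optimal. The result also covers mixtures with any number of components, including mixtures that separate into several phases.

## 1. Introduction and results

### 1.1 The problem and previous work

When the mass of a Becker–Döring system is supercritical, the excess moves into ever larger clusters. Suppose a cluster of size $k$ has attachment rate of order $k^\alpha$ and surface energy of order $k^{1-\gamma}$. The theory of Lifshitz, Slyozov and Wagner (LSW) [12, 22] predicts

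$$\text{cluster size}\sim t^{1/(1-\alpha+\gamma)},\qquad \text{excess free energy}\sim t^{-\beta},\qquad \beta:=\frac{\gamma}{1-\alpha+\gamma}.$$

For $\alpha=\gamma=1/3$ this is the $t^{1/3}$ law for droplet radii. Formal derivations from the Becker–Döring equations are due to Penrose [16] and Velázquez [21]. For the physical theory of mixtures see [9]. The best previous rigorous results are as follows.

- **Convergence without a rate.** For one component this is due to Ball, Carr and Penrose [2], Ball and Carr [1], and Slemrod [20]. Scholten developed the two-component theory [18]. Under a concavity assumption on the binding energy, he proved that every initial datum has a solution whose free energy tends to its infimum [19].
- **Rates for subcritical mass.** See [3, 4, 10, 13]. The survey [8] lists the supercritical rate as open, and [5] singles out the growth rate of the large clusters as an important problem.
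- **Scaling limits.** Niethammer [14] showed that suitably prepared sequences of solutions converge, on bounded intervals of rescaled time, to solutions of the LSW transport equation. See also [17]. This gives no decay rate, since Dirac masses are stationary for that equation.
- **Bounds for LSW models.** The Kohn–Otto method [11] gives one-sided, time-averaged bounds, which say that coarsening is not too fast [5, 7]. Two-sided bounds for the LSW equation require conditions on the data near the end of their support [6, 15].

To my knowledge, no decay rate was known for supercritical Becker–Döring solutions, even with one component.

### 1.2 Setting

Let $d\ge1$ and $\Omega=\mathbb N_0^d\setminus\{0\}$. Write $|x|=\sum_i|x_i|$ and $\hat x=x/|x|$, and let $\Sigma$ be the unit simplex. Put $\nabla_i\varphi(k)=\varphi(k+e_i)-\varphi(k)$. The density of clusters of type $k$ is $c_k$, and $z_i=c_{e_i}$. The equations are

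$$\dot c_k=\sum_i(J_{k-e_i,i}-J_{k,i})-\sum_i\mathbf 1_{k=e_i}\sum_{l}J_{l,i},\qquad J_{k,i}=a_{k,i}z_ic_k-b_{k+e_i,i}c_{k+e_i}.$$

Terms indexed outside $\Omega$ are zero. For $d=2$ this is the system of [18]. We assume detailed balance:

$$b_{k+e_i,i}=a_{k,i}\,p_i(k+e_i),\qquad p_i(k)=Q_{k-e_i}/Q_k,\qquad Q_{e_i}=1.$$

**(H1)** We have $a_{k,i}\asymp|k|^\alpha$ with $0\le\alpha<1$, and
$$Q_k=\frac{|k|!}{k_1!\cdots k_d!}\,e^{-E(k)-G(k)}.$$
Here $E\in C^3([0,\infty)^d\setminus\{0\})$ is homogeneous of degree $1$, and $\nabla_iG(k)\to0$ as $|k|\to\infty$.

**(H2)** We have $G=S+R$, where $S\in C^3([0,\infty)^d\setminus\{0\})$ is positive and homogeneous of degree $1-\gamma$. Here $0<\gamma<1$ if $d=1$, and $0<\gamma<1/2$ if $d\ge2$. For some constants $\mu_i>0$,
$$\nabla_iR=o(|k|^{-\gamma}),\quad \nabla_i\nabla_jR=o(|k|^{-1-\gamma}),\quad \nabla_ja_{k,i}=O(|k|^{\alpha-1}),\quad \frac{a_{k,i}}{a_{k,1}}=\mu_i+O(|k|^{-\gamma}).$$

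These hypotheses include the standard one-component rates $a_k=k^\alpha$, $b_k=a_k(z_s+qk^{-\gamma})$ of [14, 16]. They also include the idealised Kelvin model of [18], and non-ideal mixtures with composition-dependent surface tension.

A *solution* is a nonnegative, componentwise continuous solution of the integrated equations with $\sum|k|c_k$ locally bounded in time. Since all rates are $O(|k|^\alpha)$, truncation and the Arzelà–Ascoli theorem give a global solution for every datum of finite mass, as in [2]. We assume that all components of $\rho=\sum kc_k(0)$ are positive.

For $y\in(0,\infty)^d$ define
$$\pi^y_k=Q_ky^k,\qquad \mathcal E=\Big\{y:\sum|k|\pi_k^y<\infty\Big\},\qquad \Phi(y)=\rho\cdot\log y-\sum\pi^y_k,$$
$$F(x)=\sum_ix_i\log\hat x_i+E(x),\qquad I_y(x)=F(x)-x\cdot\log y.$$
The relative free energy is $H(c|\pi^y)=\sum\pi^y_k\Psi(c_k/\pi^y_k)$, where $\Psi(x)=x\log x-x+1$.

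### 1.3 Results

The first theorem identifies the limit. It extends the conclusion of [19] to all $d$ and all solutions, with no convexity assumption on $F$. (Unlike [19], we exclude $\alpha=1$.)

**Theorem 1.** *Assume (H1). Then $\Phi$ has a unique maximiser $z^*$ on $\mathcal E$. With $\pi=\pi^{z^*}$, every solution satisfies $H(t):=H(c(t)|\pi)\downarrow0$. In particular $c_k(t)\to\pi_k$ for all $k$.*

Let $m=\rho-\sum k\pi_k$ be the excess mass, and call $\rho$ *supercritical* if $m\ne0$. The function $I=I_{z^*}$ is nonnegative. Its zeros in $\Sigma$ are the compositions of the condensed phases.

**(N)** The zeros of $I$ in $\Sigma$ are linearly independent vectors $\theta^1,\dots,\theta^{j_0}$, with $j_0\ge1$. Each Hessian $F''(\theta^j)$ has rank $d-1$, and $m=\sum_jm_j\theta^j$ with all $m_j>0$.

Under (H2), condition (N) holds for **every** supercritical mass if $F''$ is positive semidefinite of rank $d-1$ on $(0,\infty)^d$; see Section 4. This covers $d=1$ and all ideal mixtures, for which $E$ is linear.

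**Theorem 2 (coarsening law).** *Assume (H1), (H2) and (N). If $d\ge2$, assume also*
$$\sum_{|k|\ge n}|k|c_k(0)=O(n^{-(1-\alpha)\beta}).\tag{1}$$
*Then for every solution there is a constant $C$ such that, for all large $t$,*
$$\boxed{\;C^{-1}\,t^{-\beta}(\log t)^{-\beta\gamma/(1-\alpha)}\le H(t)\le C\,t^{-\beta}(\log t)^{\beta}.\;}\tag{2}$$
*Moreover $\limsup_{t\to\infty}t^\beta H(t)>0$. The excess mass lies between the sizes*
$$L_-=(t/\log t)^{1/(1-\alpha+\gamma)},\qquad L_+=t^{1/(1-\alpha+\gamma)}(\log t)^{\beta/(1-\alpha)},$$
*in the sense that, for each $j$ and each small $\eta>0$,*
$$\lim_{K\to\infty}\limsup_{t\to\infty}\Bigg|\sum_{L_-/K\le|k|\le KL_+,\ |\hat k-\theta^j|\le\eta}|k|c_k(t)-m_j\Bigg|=0.\tag{3}$$

**Theorem 3 (the logarithm is needed).** *Let $d=1$ and assume (H1) and (H2). For every supercritical $\rho$ there is an initial datum of mass $\rho$ such that*
$$\limsup_{t\to\infty}t^\beta(\log t)^{-b}H(t)=\infty\qquad\text{for every }b<\beta.$$

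We do not prove convergence to a self-similar profile. We also leave open whether the logarithms can be removed for finitely supported data.

**Idea of the proof.** A population of equal large clusters dissipates almost no energy, so an inequality between energy and dissipation cannot give the LSW rate by itself. We show that decay slower than (2) would force such a population to exist and to persist. But surface tension makes the sizes of two clusters drift apart exponentially, and the randomness of attachment supplies the initial separation. A functional of *pairs* of clusters turns this into a bound on the lifetime of the population.

Some ingredients are borrowed. Lemma 2 is a dissipation inequality of Kohn–Otto type. Lemma 3 uses the usual integration by parts behind Hardy inequalities. The variational description of $z^*$ and the matching of time scales in Section 3 follow [18, 19]. The indefinite form in Section 5 is modelled on Chetaev's instability functions.

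Throughout, $C$ and $\kappa$ denote large and small positive constants, and $\psi(x)=\min\{1,(x-1)_+\}$.

## 2. Basic estimates

Assume (H1), and put $P_i(x)=\hat x_ie^{\partial_iE(x)}$. This function is homogeneous of degree $0$. From the form of $Q$ and Stirling's formula,
$$p(k)-P(k)\to0,\qquad I_y(x)=\sum_ix_i\log\frac{P_i(x)}{y_i},\qquad -\log\pi^y_k=I_y(k)+G(k)+O(\log(1+|k|)).\tag{4}$$
In particular $p$ is bounded. Define
$$\mathcal L\varphi(k)=\sum_i\big[a_{k,i}z_i\nabla_i\varphi(k)-b_{k,i}\nabla_i\varphi(k-e_i)\big].$$
If $\varphi$ has bounded differences, then
$$\frac d{dt}\sum\varphi(k)c_k=\sum_{k,i}J_{k,i}\big(\nabla_i\varphi(k)-\varphi(e_i)\big)=\sum_kc_k\mathcal L\varphi(k)-\sum_{k,i}\varphi(e_i)J_{k,i}.\tag{5}$$
To see this, multiply $\varphi$ by $1-\psi(|k|/n)$ and use dominated convergence. The same argument applies to the time-dependent test functions used below. Taking $\varphi=k_i$ shows that $\rho$ is conserved.

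Set
$$V(c)=\sum c_k\Big(\log\frac{c_k}{Q_k}-1\Big),\qquad D=\sum_{k,i}D_{k,i},\qquad D_{k,i}=J_{k,i}\log\frac{z_ic_k}{p_i(k+e_i)c_{k+e_i}}\ge0.$$

**Lemma 1.** *Along every solution, $V$ is bounded and $V(c(t_1))-V(c(t_2))=\int_{t_1}^{t_2}D$ for $0<t_1<t_2$.*

*Proof.* Put $\lambda_k=\log(c_k/Q_k)$. Then $c_k|\lambda_k|\le C(|k|c_k+e^{-|k|/2})$, so $\sum c_k|\lambda_k|\le C$.

The loss terms in the equation for $c_k$ are at most $C_kc_k$. Since $\rho_i>0$, fragmentation makes each $z_i$ positive for $t>0$. Attachment then makes every $c_k$ positive.

Let $\chi=1-\psi(|k|/n)$. On each edge $\{k,k+e_i\}$, let $k'$ be the endpoint where $c$ is larger and $k''$ the other one. Then $\nabla_i(\chi\lambda)=\chi(k'')\nabla_i\lambda+\lambda_{k'}\nabla_i\chi$. Hence
$$\frac d{dt}\sum\chi c(\lambda-1)=-\sum\chi(k'')D_{k,i}+\sum J_{k,i}\lambda_{k'}\nabla_i\chi-\sum(1-\chi(k''))J_{k,i}\log z_i.$$
Since $|J_{k,i}|\le C|k|^\alpha c_{k'}$, the last two sums are $O(n^{\alpha-1})$, locally uniformly in $t>0$. Integrate and let $n\to\infty$. ∎

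For a real sequence $\phi$ put $(B_i\phi)_k=\sqrt{z_i}\,\phi_k-\sqrt{p_i(k+e_i)}\,\phi_{k+e_i}$. The elementary bounds for the logarithmic mean give
$$4a_{k,i}(B_i\sqrt c)_k^2\le D_{k,i},\qquad J_{k,i}^2\le C|k|^\alpha(c_k+c_{k+e_i})D_{k,i}.\tag{6}$$
Define
$$\mathcal T(n,t)=\sum_{|k|\ge n}|k|c_k(t),\qquad \Lambda(t)=\Big(\int_0^t\sqrt D\Big)^2.$$

**Lemma 2 (transport).** *For $n\ge2$,*
$$\mathcal T(4n,t)\le C\big(\mathcal T(n,0)+n^{-1}+n^{\alpha-1}\Lambda(t)\big).$$

*Proof.* Let $\varphi=(\sqrt{|k|}-\sqrt n)_+^2$ and $Y=n^{-1}+\sum\varphi c$. At either endpoint $l$ of an edge, $|\nabla_i\varphi|^2\le C(\varphi(l)+1)|l|^{-1}\mathbf 1_{|l|\ge n-1}$. By (5), (6) and Cauchy–Schwarz, $|\dot Y|\le C\sqrt{n^{\alpha-1}DY}$. Integrate, and use $\varphi\ge|k|/4$ for $|k|\ge4n$. ∎

The next lemma says that dissipation controls the driving force $z-p(k)$. Put
$$\omega(k)=|k|^{-2}+\max_{i:\,k_i\ge1}|p_i(k)-p_i(k-e_i)|.$$
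By (4), $\omega(k)\to0$.

**Lemma 3 (force).** *Let $w=w(|k|)>0$ be nondecreasing, with $w/|k|^2$ nonincreasing. If $\sum w\phi_k^2<\infty$ and $n\ge2$, then*
$$\sum_{|k|\ge2n}w\,|z-p(k)|^2\phi_k^2\le C\sum_{|k|\ge n}w\Big(\sum_i(B_i\phi)_k^2+\omega(k)\phi_k^2\Big).$$
*The constant is independent of $w$, $\phi$, $n$ and time.*

*Proof.* Fix $i$. Put $f_k=z_i-p_i(k)$, $g_k=\psi(|k|/n)\sqrt w$ and $\varphi_k=g_k^2f_k$. We have
$$z_i\phi_k^2-p_i(k+e_i)\phi_{k+e_i}^2=2\sqrt{z_i}\,\phi_k(B_i\phi)_k-(B_i\phi)_k^2.$$
Multiplying by $\varphi_k$ and summing by parts gives
$$\sum g_k^2f_k^2\phi_k^2=\sum\varphi_k\big[2\sqrt{z_i}\,\phi_k(B_i\phi)_k-(B_i\phi)_k^2\big]-\sum p_i(k)(\varphi_k-\varphi_{k-e_i})\phi_k^2.$$
Only terms with $|k|\ge n$ contribute. Since $0\le g_k-g_{k-e_i}\le C\sqrt w/|k|$,
$$|\varphi_k-\varphi_{k-e_i}|\le Cg_k|f_k|\sqrt w/|k|+w\,\omega(k).$$
Now $f$ and $p$ are bounded, so Young's inequality finishes the proof. ∎

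## 3. Proof of Theorem 1

By Lemma 1, $\int_0^\infty D<\infty$. Hence $\Lambda(t)=o(t)$, and Lemma 2 gives $\mathcal T(t^{1/(1-\alpha)},t)\to0$.

Choose $t_j\to\infty$ with $t_jD(t_j)\to0$ and $z(t_j)\to y\in[0,\infty)^d$. By (6) and induction on $|k|$, $c_k(t_j)\to Q_ky^k$. This limit has finite mass by Fatou's lemma.

Apply Lemma 3 with $\phi=\sqrt{c(t_j)}$ and $w=\min\{|k|,t_j|k|^\alpha\}$. Together with (4) and the tail bound, it gives
$$\lim_{n\to\infty}\limsup_{j\to\infty}\sum_{|k|\ge n}|k|\,g(\hat k)\,c_k(t_j)=0\tag{7}$$
for $g=|y-P|^2$. By compactness, (7) then holds for every continuous $g\ge0$ on $\Sigma$ that vanishes on $\{P=y\}$.

If $y_i=0$, we may take $g(\theta)=\theta_i$. This gives $\rho_i=0$, a contradiction. So $y\in\mathcal E$.

Next take $g=|I_y|$, which is allowed by (4). We have
$$\pi^y_k\Psi(c_k/\pi^y_k)\le\pi^y_k+c_k\big(C+|I_y(k)|+o(|k|)\big),$$
so $H(c(t_j)|\pi^y)\to0$. For every $y'\in\mathcal E$,
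$$0\le H(c(t)|\pi^{y'})=V(c(t))-\Phi(y').\tag{8}$$
Thus $V(c(t))\downarrow\Phi(y)$, and $y$ maximises $\Phi$. The maximiser is unique because $\Phi$ is strictly concave in $\log y$ on the convex set $\log\mathcal E$. ∎

## 4. The structure of large clusters

From now on assume (H2) as well. For $k_i\ge1$ and $|k|\ge2$,
$$p_i(k)=P_i(k)\,e^{\sigma_i(k)+O(1/|k|)},\qquad \sigma_i(k)=\partial_iS(k)+\nabla_iR(k-e_i)=O(|k|^{-\gamma}).\tag{9}$$
Thus $\omega(k)=O(1/|k|)$. If $d=1$, then $E$ is linear and $\omega(k)=O(k^{-1-\gamma})$. In both cases there is $\gamma_0>0$ with
$$\omega(k)\le C|k|^{-2\gamma-\gamma_0}.\tag{10}$$
This is the only use of the restriction $\gamma<1/2$ for $d\ge2$.

By (4), $-\log\pi^y_k=I_y(k)+(1+o(1))S(k)$. Hence $\mathcal E=\{y:I_y\ge0\}$. Euler's identity and (9) give
$$\sum_{i:\,k_i\ge1}\hat k_i\log\frac{p_i(k)}{y_i}=I_y(\hat k)+\big((1-\gamma)S(\hat k)+o(1)\big)|k|^{-\gamma}.$$
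So there is $n_0$ such that, uniformly for $y\in\mathcal E$ near $z^*$,
$$|y-p(k)|\ge\kappa|k|^{-\gamma}\qquad(|k|\ge n_0).\tag{11}$$

The zeros of $I$ lie in the interior of $\Sigma$, because $x\log x$ has slope $-\infty$ at $0$. In the interior, $\partial_iF=\log P_i$. Hence $P(\theta)=z^*$ exactly at the zeros of $I$.

Under (N), choose $\eta_0$ so that the sets $\Sigma_j=\{\theta\in\Sigma:|\theta-\theta^j|\le\eta_0\}$ are disjoint and interior, and $F$ is uniformly convex on each. Put
$$\Gamma_j(\eta)=\{k:|\hat k-\theta^j|\le\eta\}.$$

**Lemma 4 (lever rule).** *As $n,t\to\infty$, the mass of the clusters with $|k|\ge n$ and $\hat k$ outside any fixed neighbourhood of $\{I=0\}$ tends to zero. Also*
$$\sum_{|k|\ge n}kc_k(t)=m+O(n^\gamma H(t))+o(1).\tag{12}$$
*Under (N), for $0<\eta\le\eta_0$,*
$$\sum_{k\in\Gamma_j(\eta),\ |k|\ge n}|k|c_k(t)=m_j+O(n^\gamma H(t))+o(1),\tag{13}$$
*with the $O$-constant independent of $\eta$.*

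*Proof.* Use Young's inequality $xu\le\Psi(x)+e^u$ with $x=c_k/\pi_k$ and $u=-\frac12\log\pi_k$. It gives
$$(I(k)+|k|^{1-\gamma})c_k\le C\pi_k\Psi(c_k/\pi_k)+Ce^{-\kappa|k|^{1-\gamma}}.$$
The first claim follows. It also follows that the mass in $n_1\le|k|<n$ is at most $Cn^\gamma H$ plus a quantity that vanishes as $n_1\to\infty$. Since $c_k\to\pi_k$, this proves (12). Linear independence of the $\theta^j$ gives (13). ∎

If $F''$ is positive semidefinite of rank $d-1$ everywhere, then $I$ has at most one zero in $\Sigma$. When $m\ne0$, Lemma 4 shows that the zero exists and equals $\hat m$. So (N) holds, as claimed in Section 1. We assume (N) from now on.

The Jacobian of $P$ is $P'=\operatorname{diag}(P)F''$, and $F''(x)x=0$. With uniform convexity this gives, for $\theta,\theta'\in\Sigma_j$,
$$|P(\theta)-P(\theta')|\asymp|\theta-\theta'|,\qquad \sum_i\theta_i\frac{P_i(\theta)-P_i(\theta')}{P_i(\theta)}=O(|\theta-\theta'|^2).\tag{14}$$

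**Lemma 5.** *If $k,l\in\Gamma_j(\eta_0)$, $|l|\ge2|k|$ and $|k|$ is large, then $|p(k)-p(l)|\ge\kappa|k|^{-\gamma}$.*

*Proof.* We may assume $|p(k)-p(l)|\le|k|^{-\gamma}$. Then (9) and (14) give $|\hat k-\hat l|\le C|k|^{-\gamma}$. They also give
$$\sum_i\hat k_i\frac{p_i(k)-p_i(l)}{P_i(k)}=(1-\gamma)S(\hat k)\big(|k|^{-\gamma}-|l|^{-\gamma}\big)+o(|k|^{-\gamma}).\qquad∎$$

**Lemma 6 (far tail).** *If (1) holds, then $\mathcal T((\vartheta t)^{1/(1-\alpha)},t)=O(t^{-\beta})$ for every $\vartheta>0$.*

*Proof.* Let $\|k\|^2=\sum k_i^2/(\mu_iz_i^*)$ and $\xi(k)=\|k\|^{1-\alpha}$. Then $\mathcal L\xi$ is bounded. As $|k|$ and time tend to infinity,
$$\mathcal L\xi=(1-\alpha)a_{k,1}\|k\|^{-1-\alpha}\sum_ik_i\Big(1-\frac{P_i(k)}{z_i^*}\Big)+o(1).$$
The sum is at most $-I(k)\le0$, because $1-x\le-\log x$. So for $\varepsilon>0$ there are $n_1$ and a bounded function $v(s)\ge0$, equal to $\varepsilon$ for large $s$, such that $\mathcal L\xi\le v(s)-\varepsilon/2$ at time $s$ whenever $|k|\ge n_1$.

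The function $g(x)=(\log(1+e^{\delta x}))^{1/(1-\alpha)}$ satisfies $0\le g''\le C\delta g'$. Fix a large $t$, and put
$$\varphi(k,s)=g\Big(\xi(k)-\varepsilon t-\int_0^sv\Big).$$
The jumps of $\xi$ are $O(|k|^{-\alpha})$ and the rates are $O(|k|^\alpha)$. So for small $\delta$ and $|k|\ge n_1$,
$$(\partial_s+\mathcal L)\varphi\le(C\delta-\varepsilon/2)g'\le0.$$
The remaining terms in (5) are $O(e^{-\kappa t})$. Therefore
$$\sum\varphi(k,t)c_k(t)\le C\,\mathcal T(\kappa t^{1/(1-\alpha)},0)+Cte^{-\kappa t}=O(t^{-\beta}).$$
Finally, $\varphi(k,t)\ge\kappa|k|$ where $\xi(k)\ge6\varepsilon t$. Choose $\varepsilon$ small compared with $\vartheta$. ∎

## 5. Two clusters separate

Fix one phase, and write $\theta=\theta^j$ and $\Gamma=\Gamma_j$. Let $\mathcal L^{(2)}$ act on functions of $(k,l)$ as $\mathcal L$ in $k$ plus $\mathcal L$ in $l$.

**Lemma 7.** *For each $\varepsilon\in(0,1)$ there are $\eta\in(0,\eta_0/2]$ and $\kappa,C>0$ with the following property. For large $L$ and $h=L^{-\gamma}$, there is a function $U(k,l)$ such that, whenever*
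$$k,l\in\Gamma(2\eta),\qquad \varepsilon L/2\le|k|,|l|\le4L/\varepsilon,\qquad|z-z^*|\le\eta,$$
*we have $|U|\le C\log L$, a unit step in $k$ or $l$ changes $U$ by at most $Ch$, and*
$$\mathcal L^{(2)}U\ge L^{\alpha-1}(\kappa h-Cf),\qquad f:=|z-p(k)|+|z-p(l)|.\tag{15}$$

*Proof.* Constants may depend on $\varepsilon$ but not on $\eta$. Put
$$X=k/L,\quad Y=l/L,\quad\Delta=|X-Y|,\quad u=P(X)-P(Y),\quad \mathbf n_i(X)=\frac{\hat X_i}{\mu_iP_i(X)}.$$
Define
$$r=\mathbf n(X)\cdot(X-Y),\qquad\Theta=\sum_i\frac{\mu_iu_i^2}{z_i^*},\qquad q=r^2-\lambda\Theta.$$
Thus $r$ measures the difference in size and $\Theta$ the difference in composition. By (14),
$$r=(\mathbf n(X)\cdot\hat X)(|X|-|Y|)+O(|u|),\qquad\Delta^2\asymp r^2+|u|^2.\tag{16}$$

The function $q(X,Y)$ is $C^2$, with $|q|\le C\Delta^2$ and gradient $O(\Delta)$. On the diagonal, $\partial_{X_i}^2q$ and $\partial^2_{Y_i}q$ both equal $2\mathbf n_i^2+O(\lambda)$, and $\mathbf n_i\ge\kappa$. Fix $\lambda>0$ so small that these derivatives are at least $\kappa$ on a fixed neighbourhood of the diagonal.

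*The relative drift.* Let
$$v_i(k)=L^{-\alpha}(a_{k,i}z_i-b_{k,i})=L^{-\alpha}a_{k,i}(z_i-p_i(k))+O(1/L).$$
Sum the difference bounds of (H2) along a shortest lattice path from $k$ to $l$ through their coordinatewise maximum. This gives
$$|a_{k,i}-a_{l,i}|\le CL^\alpha\Delta,\qquad\sigma_i(k)-\sigma_i(l)=h\big(\partial_iS(X)-\partial_iS(Y)\big)+o(h)\Delta.$$
With $A=L^{-\alpha}a_{k,1}\asymp1$, we obtain from (9)
$$v_i(k)-v_i(l)=-A\mu_i\Big[u_i+hP_i(X)\big(\partial_iS(X)-\partial_iS(Y)\big)\Big]+O(\mathcal R),\tag{17}$$
where
$$\mathcal R=f\Delta+h|u|+o(h)\Delta+1/L.$$
In this proof a dot denotes the derivative in $(X,Y)$ along $(v(k),v(l))$. Note that $|v(k)|+|v(l)|\le C(f+1/L)$.

*Sizes separate.* We have $\dot r=\mathbf n(X)\cdot(v(k)-v(l))+O(\mathcal R)$. By (14), $\sum\mathbf n_i\mu_iu_i=O(|u|^2)$. This is $O(\mathcal R)$, because $|u|\le f+Ch$ and $|u|\le C\Delta$. Euler's identity for $S$ and (17) now give
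$$\dot r=Ah(1-\gamma)S(\hat X)\big(|Y|^{-\gamma}-|X|^{-\gamma}\big)+O(\mathcal R).$$
By (16),
$$r\dot r\ge\kappa hr^2-C\Delta\mathcal R.\tag{18}$$

*Compositions contract.* Put $\tilde u_i=\mu_iu_i$. By (17),
$$\dot u=-AP'(X)\tilde u+O\big((f+h)\Delta+1/L\big).$$
Since $P'=\operatorname{diag}(P)F''$ and $|\hat X-\theta|\le2\eta$,
$$\dot\Theta=-2A|X|^{-1}\,\tilde u\cdot F''(\theta)\tilde u+O(\eta|u|^2+\Delta\mathcal R).$$
The matrix $F''(\theta)$ is positive semidefinite with kernel $\mathbb R\theta$, and $\mathbf n(\theta)\cdot\theta>0$. On the other hand, $\mathbf n(\theta)\cdot\tilde u=O(\eta|u|)$ by (14). So for small $\eta$,
$$\dot\Theta\le-\kappa|u|^2+C\Delta\mathcal R.\tag{19}$$

Together, (16), (18) and (19) give $\dot q\ge\kappa(h\Delta^2+|u|^2)-C\Delta\mathcal R$. The error terms satisfy
$$h|u|\Delta\le h^{1/2}(h\Delta^2+|u|^2),\qquad\frac\Delta L\le(hL)^{-1/2}\Big(h\Delta^2+\frac1L\Big),\qquad f\Delta^2\le Cf(|q|+|u|^2).$$
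Here $h\to0$, $hL\to\infty$ and $f\le C\eta+o(1)$. After fixing $\eta$ small, we get
$$\dot q\ge\kappa h\Delta^2-Cf|q|-o(1/L).$$

*Fluctuations.* By Taylor's formula, $\mathcal L^{(2)}q$ equals $L^{\alpha-1}\dot q$ plus a second-order remainder. Near the diagonal this remainder is at least $\kappa L^{\alpha-2}$, by the choice of $\lambda$. Elsewhere it is $O(L^{\alpha-2})=o(L^{\alpha-1}h\Delta^2)$. Therefore
$$\mathcal L^{(2)}q\ge L^{\alpha-1}\big[\kappa(h\Delta^2+1/L)-Cf|q|\big].\tag{20}$$

*Definition of $U$.* Let $q_0=K/(hL)$ with $K$ a large constant. Put $g(x)=\operatorname{arsinh}(x/q_0)$ and $U=g(q)$. Then
$$g'(x)=(x^2+q_0^2)^{-1/2},\qquad|g''|\le g'/q_0.$$
A unit step changes $q$ by $O((\Delta+1/L)/L)=O(hq_0)$. This gives the stated bounds on $U$ and its increments. It also gives
$$\mathcal L^{(2)}U\ge g'(q)\Big[\mathcal L^{(2)}q-\frac CKL^{\alpha-1}h(\Delta^2+L^{-2})\Big].$$
For $K$ large, (20) shows that the bracket is at least $L^{\alpha-1}[\kappa h(\Delta^2+q_0)-Cf|q|]$. Since $g'(q)(\Delta^2+q_0)\ge\kappa$ and $g'(q)|q|\le1$, this proves (15). ∎

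## 6. Proof of Theorem 2

Suppose the upper bound in (2) fails. Then there is a sequence $t\to\infty$ along which $H(t)(t/\log t)^\beta$ tends to infinity and equals its maximum over $[3,t]$. All limits in Steps 1–4 are along this sequence. Put
$$h=H(t)\to0,\qquad L=h^{-1/\gamma},\qquad T=L^{1-\alpha+\gamma}=h^{-1/\beta}.$$
Then
$$t^{-\beta}=o(h),\qquad T\log L=o(t),\qquad H(s)\le h\,(t/s)^\beta\quad(3\le s\le t).$$
Summing $\int_s^{2s}\sqrt D\le\sqrt{sH(s)}$ over dyadic intervals gives $\Lambda(t)\le Cth$.

Choose $\tau$ with
$$T\log L=o(\tau),\qquad\tau=o(t),\qquad\tau\le T\log^2L.\tag{21}$$
By averaging, there is $s\in[t/2,3t/4]$ with
$$D(s)+\frac1\tau\int_s^{s+\tau}D\le\frac{Ch}t.\tag{22}$$
On $[s,s+\tau]$ we have $h\le H\le2h$, and $z\to z^*$ uniformly.

### Step 1. At time $s$ the monomers are close to saturation

By (13) and Lemma 2, there is a constant $K$ such that each cone $\Gamma_j(\eta_0)$ carries mass at least $m_j/2$ in the range
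$$L/K\le|k|\le(Kth)^{1/(1-\alpha)}.$$
Apply Lemma 3 with $\phi=\sqrt c$, $n=L/(2K)$ and $w=\min\{|k|,Kth|k|^\alpha\}$. By (10) and (22), the sum of $|k||z-p(k)|^2c_k$ over this range is at most $Ch^2$. With (9), it follows that each cone contains some $l$ with $|z-P(l)|\le Ch$.

Let $g_j(y)=\min_{\Sigma_j}I_y$. The minimiser is unique, so $g_j$ is $C^1$. Its gradient with respect to $\log y$ at $z^*$ is $-\theta^j$.

For $\theta\in\Sigma_j$, the function $I_{P(\theta)}$ is convex on $\Sigma_j$ and vanishes at $\theta$ together with its gradient. So $g_j(P(\theta))=0$. Hence $|g_j(z)|\le Ch$ for all $j$. Since the $\theta^j$ are linearly independent, the implicit function theorem gives $y$ with
$$|y-z|\le Ch,\qquad g_j(y)=0\ \text{ for all }j.$$

We claim that
$$0\le I_y(\theta)\le C|y-P(\theta)|^2\qquad(\theta\in\Sigma).\tag{23}$$
Outside $\bigcup_j\Sigma_j$, both $I_y$ and $|y-P|$ are bounded below by a positive constant, because $y\to z^*$. On $\Sigma_j$, the minimum value $0$ is attained at an interior point. By homogeneity the full gradient of $I_y$ vanishes there, so $P=y$ at that point. Now (14) gives (23). In particular $y\in\mathcal E$.

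### Step 2. At time $s$ a positive mass sits at sizes of order $L$

Put
$$\phi=\sqrt{c(s)}-\sqrt{\pi^y},\qquad W=\sum\big(I_y(k)+|k|^{1-\gamma}\big)\phi_k^2.$$
We have $\Psi(x)\le C(\sqrt x-1)^2(1+\log_+x)$. Using (8) and the maximality of $z^*$,
$$h\le H(s)\le H(c(s)|\pi^y)\le CW.\tag{24}$$

Note that $B_i\sqrt{\pi^y}=(\sqrt{z_i}-\sqrt{y_i})\sqrt{\pi^y}$. By (6) and induction on $|k|$, we get $\phi_k^2\le C_k(D(s)+h^2)=o(W)$ for each fixed $k$. Consequently
$$\sum|k|^{b}\phi_k^2=o(W)\qquad\text{for every }b<1-\gamma.$$
Let $\vartheta>0$, and apply Lemma 3 with $n=2$ and $w=\min\{|k|^{1+\gamma},\vartheta t|k|^\alpha\}$. By (10) and (22),
$$\sum w|z-p(k)|^2\phi_k^2\le C\vartheta tD(s)+Ch^2+o(W)\le C\vartheta h+o(W).\tag{25}$$
Here $C$ does not depend on $\vartheta$. We use (25) twice.

First, (9) and (23) give
$$I_y(k)\le C|k|\big(|z-p(k)|^2+h^2+|k|^{-2\gamma}\big).$$
We have $w\ge|k|$ when $|k|^{1-\alpha}\le\vartheta t$. By Lemma 6, larger clusters contribute $O(t^{-\beta})=o(W)$ to $\sum I_y\phi^2$. Thus
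$$\sum I_y(k)\phi_k^2\le C\vartheta h+o(W).$$
If $d=1$, then $I_y\equiv0$, so Lemma 6 and hypothesis (1) are not needed.

Second, (11) and $|y-z|\le Ch$ give $|z-p(k)|\ge\kappa|k|^{-\gamma}$ for $n_0\le|k|\le\delta_0L$, where $\delta_0>0$ is a small constant. In this range $w=|k|^{1+\gamma}$, since $T=o(t)$. Thus
$$\sum_{|k|\le\delta_0L}|k|^{1-\gamma}\phi_k^2\le C\vartheta h+o(W).$$

Fix $\vartheta$ small. By (24), and since the tail of $\pi^y$ is negligible,
$$\sum_{|k|>\delta_0L}|k|^{1-\gamma}c_k(s)\ge\kappa h.$$
Sizes above $K'L$ contribute at most $|\rho|K'^{-\gamma}h$ to this sum. So a mass bounded away from zero lies at sizes comparable to $L$.

By Lemma 4, after passing to a subsequence, there are a phase $j$ and $\delta\in(0,1)$ such that, for every fixed $\eta>0$, eventually
$$\sum_{k\in\Gamma_j(\eta/2),\ \delta L\le|k|\le L/\delta}|k|c_k(s)\ge\delta.\tag{26}$$
Write $\Gamma=\Gamma_j$ and $\theta=\theta^j$.

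### Step 3. This population persists on $[s,s+\tau]$

Let $\varepsilon\le\delta/2$ be small, to be fixed below, and take $\eta$ from Lemma 7. Put $\zeta(k)=1-\psi(2|\hat k-\theta|/\eta)$ and
$$N=L\sum\zeta(k)\,\psi\Big(\frac{|k|}{\varepsilon L}\Big)c_k,\qquad M=\sum|k|\,\zeta(k)\,\psi\Big(\frac{\varepsilon|k|}L\Big)c_k.$$
So $N$ is the rescaled number of large clusters, and $M$ is the mass of the very large ones. By (26), and by (13) with $n=\sqrt L$,
$$N(s)\ge\delta^2,\qquad M(s)\le m_j-\delta+o(1).$$
We claim that, throughout $[s,s+\tau]$,
$$N\ge\delta^2/2,\qquad M\le m_j-\delta/2.\tag{27}$$

Work on the maximal subinterval starting at $s$ on which (27) holds. Define
$$\mathcal A_1=\{k\in\Gamma(\eta):8\varepsilon L\le|k|\le2L/\varepsilon\},\qquad\mathcal A_2=\{k\in\Gamma(\eta):\varepsilon L\le|k|\le L/(8\varepsilon)\}.$$
By (13), (27) and mass conservation,
$$\sum_{\mathcal A_1}|k|c_k\ge\delta/2-C\varepsilon^\gamma-o(1),\qquad L\sum_{\mathcal A_2}c_k\ge\delta^2/2-8\varepsilon|\rho|.$$
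Here $C$ is independent of $\varepsilon$ and $\eta$. Fix $\varepsilon$ so that the right sides are eventually at least $\delta/4$ and $\delta^2/4$. From now on constants may depend on $\varepsilon$ and $\eta$.

Write $\nu(\mathcal A)=\sum_{k\in\mathcal A}|k|^\alpha c_k$. Then
$$\nu(\mathcal A_1),\ \nu(\mathcal A_2)\ge\kappa L^{\alpha-1},\qquad\nu(\{|k|\ge\varepsilon L/2\})\le CL^{\alpha-1}.$$
Lemma 3 with $w=|k|^\alpha$, together with (10), gives
$$\sum_{|k|\ge\varepsilon L/2}|k|^\alpha|z-p(k)|^2c_k\le C\tilde D,\qquad\tilde D:=D+L^{-\gamma_0}h/T.\tag{28}$$
By (21) and (22),
$$\int_s^{s+\tau}\tilde D=o(h).\tag{29}$$

Let $\mathcal B_1,\mathcal B_2,\mathcal B_3$ be the subsets of $\{k\in\Gamma(2\eta):|k|\ge\varepsilon L/2\}$ on which, respectively,
$$|k|\le4\varepsilon L,\qquad|k|\ge L/(4\varepsilon),\qquad|\hat k-\theta|\ge\eta/4.$$
Let $\mathcal B$ be their union. For $i=1,2$, $k\in\mathcal A_i$ and $l\in\mathcal B_i$, Lemma 5 gives
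$$\kappa h^2\le|z-p(k)|^2+|z-p(l)|^2.$$
Summing against $\nu\otimes\nu$ and using (28) yields $h^2\nu(\mathcal A_i)\nu(\mathcal B_i)\le CL^{\alpha-1}\tilde D$. On $\mathcal B_3$ we have $|z-p(k)|\ge\kappa$, so (28) applies directly. With (6) we conclude that
$$\nu(\mathcal B)\le C\tilde D/h^2,\qquad\sum_{k,i:\ k,\,k+e_i\in\mathcal B}|J_{k,i}|\le C\tilde D/h.\tag{30}$$

The test functions defining $N$ and $M$ have uniformly bounded differences. They vary only along edges with both endpoints in $\mathcal B$. Hence $|\dot N|+|\dot M|\le C\tilde D/h$. By (29), $N$ and $M$ change by $o(1)$. So (27) and (30) hold on all of $[s,s+\tau]$.

### Step 4. The population cannot persist that long

Put
$$\chi(k)=\zeta(k)\Big[\psi\Big(\frac{|k|}{\varepsilon L}\Big)-\psi\Big(\frac{\varepsilon|k|}L\Big)\Big],\qquad\mathcal U=L^2\sum_{k,l}\chi(k)\chi(l)\,U(k,l)\,c_kc_l,$$
with $U$ from Lemma 7. By (27), $\delta^2/4\le L\sum\chi c\le C$. In particular $|\mathcal U|\le C\log L$.

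For any $\varphi$, identity (5) gives
$$\frac d{dt}\sum\chi\varphi c=\sum\chi c\,\mathcal L\varphi+\sum_{k,i}\nabla_i\chi(k)\Big[\varphi(k+e_i)J_{k,i}+b_{k+e_i,i}c_{k+e_i}\nabla_i\varphi(k)\Big].$$
Take $\varphi=U(\cdot,l)$ or $\varphi=U(l,\cdot)$. The differences of $\chi$ are $O(1/L)$ and vanish except on edges inside $\mathcal B$. By (30) and Lemma 7, the last sum is therefore $O(L^{-1}\log L\cdot\tilde D/h)$.

Now use (15) and the identity $L^{\alpha-1}h=1/T$:
$$\dot{\mathcal U}\ge\frac\kappa T-C\sum\chi(k)|k|^\alpha|z-p(k)|c_k-C\log L\,\frac{\tilde D}h.$$
By (28) and Cauchy–Schwarz, the middle sum is at most $C\sqrt{\tilde D/(hT)}$. Young's inequality gives
$$\dot{\mathcal U}\ge\frac\kappa{2T}-C\log L\,\frac{\tilde D}h.$$
Integrating over $[s,s+\tau]$ and using (29), we find $\tau\le CT\log L$. This contradicts (21), and proves the upper bound in (2).

### Step 5. Cluster sizes and the lower bound

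The upper bound gives $L_-^\gamma H(t)\le C$. By dyadic summation it also gives
$$\Lambda(t)\le Ct^{1-\beta}(\log t)^\beta=CL_+^{1-\alpha}.$$
By Lemma 2, $\mathcal T(KL_+,t)\le CK^{\alpha-1}+o(1)$. Combining this with (13) for $n=L_-/K$ proves (3).

Next take $n=KL_+$ in (12):
$$|m|\le CK^{\alpha-1}+C(KL_+)^\gamma H(t)+o(1).$$
For a large fixed $K$ this gives $H(t)\ge\kappa L_+^{-\gamma}$, which is the lower bound in (2).

Finally, suppose $H(t)=o(t^{-\beta})$. Then $\Lambda(t)=o(t^{1-\beta})$. Lemma 2 and (12) with $n=t^{\beta/\gamma}$ would give $m=0$, a contradiction. ∎

## 7. Proof of Theorem 3

Choose integers $L_j$ with $L_{j+1}\ge L_j^2$ and $\log\log L_j\ge2^j$. Let $c_{L_j}(0)=\rho2^{-j}/L_j$ for $j\ge1$, and let all other $c_k(0)$ vanish. Suppose that, for some $0\le b<\beta$,
$$H(t)\le Ct^{-\beta}(\log t)^b\qquad(t\ge3).\tag{31}$$
Take $j$ large, and put
$$L=L_j,\qquad N=c_L(0)\ge\frac{\rho}{L\log\log L},\qquad T=L^{1-\alpha+\gamma},\qquad\varepsilon=\frac{1-\gamma}8.$$
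By (31),
$$\Lambda(t)\le C(1+t)^{1-\beta}\log L\qquad(t\le T\log L).\tag{32}$$

*Following the clusters that start at size $L$.* Let $\xi_k=\sum_{i<k}1/a_i\asymp k^{1-\alpha}$, so that $\mathcal L\xi=z-p(k)$. Let $\tilde p$ be the piecewise linear function with $\tilde p(\xi_k)=p(k)$. Its slope near $\xi_k$ is $O(k^{\alpha-1-\gamma})$.

Solve $\dot x=z(t)-\tilde p(x)$ with $x(0)=\xi_L$. Define $n(t)$ by $\xi_n\le x<\xi_{n+1}$, and set
$$w(t)=L^{1-\alpha-2\varepsilon}\exp\Big(C_0\int_0^tn^{\alpha-1-\gamma}\Big).$$
Let $t_*\le T\log L$ be the supremum of the times up to which
$$n\ge L^{1-\varepsilon/2},\qquad w\le L^{1-\alpha-\varepsilon}.\tag{33}$$
For $t<t_*$, the condition $|\xi_k-x|\le2w$ implies $k=(1+o(1))n$.

Let $g$ be smooth with $g'$ supported in $[-1,1]$, and put $y_k=(\xi_k-x)/w$. Then
$$(\partial_t+\mathcal L)g(y_k)=g'(y_k)\Big[\frac{\tilde p(x)-\tilde p(\xi_k)}w-\frac{\dot w}wy_k\Big]+O\big(n^{-\alpha}w^{-2}\mathbf 1_{|y_k|\le2}\big).$$
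For a large constant $C_0$, the bracket has the sign of $-y_k$ on the support of $g'$. Summed against $c_k$ and integrated up to $t_*$, the error term is at most
$$CT\log L\cdot\sup n^{-1-\alpha}w^{-2}\le L^{-1-2\varepsilon}.$$

We use two choices of $g$. First take a bump supported in $[-1,1]$, with $g(0)=1$ and $yg'(y)\le0$. It shows that the clusters with $|\xi_k-x|\le w$ have total density at least $N/2$. By mass conservation,
$$n(t)\le CL\log\log L.\tag{34}$$
Next take a nondecreasing $g$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Initially $\sum g(y_k)c_k\le\rho L^{-2}$. Therefore
$$\sum_{k\ge2n(t)}c_k(t)\le2L^{-1-2\varepsilon}.\tag{35}$$

*Early times.* Let $t_1=T(\log L)^{-2/(1-\beta)}$. By (5), (6) and (32), up to time $t_1$ the quantity $\sum\psi(2k/L)c_k$ changes by at most
$$CL^{-1}\sqrt{L^{\alpha-1}\Lambda(t_1)}\le CL^{-1}(\log L)^{-1/2}\le N/2.$$
It therefore stays at least $N/2$. Comparing with (35), we get $n(t)\ge L/4$ for $t<\min\{t_1,t_*\}$.

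*Late times.* Let $t_1\le t<t_*$. By (35), (32) and Lemma 2,
$$\mathcal T(2n,t)\le2L^{-\varepsilon}+\mathcal T(L^{1+\varepsilon},t)=o(1)\qquad(j\to\infty).$$
Since $m>0$, (12) gives
$$n(t)^\gamma H(t)\ge\kappa.\tag{36}$$
With (31), this yields $n^{\alpha-1-\gamma}\le C(\log L)^{b/\beta}/t$.

*Conclusion.* On $[0,t_*)$ we now have $n\ge L(\log L)^{-C}$ and
$$\int_0^{t_*}n^{\alpha-1-\gamma}\le C+C(\log L)^{b/\beta}\log\log L=o(\log L).$$
Both inequalities in (33) thus hold with room to spare, so $t_*=T\log L$.

By (34) and (36), $H(t_*)\ge\kappa(L\log\log L)^{-\gamma}$. But (31) gives $H(t_*)\le CL^{-\gamma}(\log L)^{b-\beta}$. These bounds are incompatible for large $j$. ∎
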